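\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bT}{\mathbb T}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\hN}{\widehat N}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
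\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title{Macroscopic quantum fluctuations around Gross--Pitaevskii dynamics\\ and the truncated Wigner approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bosons on the three-dimensional torus in the Gross--Pitaevskii regime, for times of order $\log N$. If the linearized Gross--Pitaevskii flow grows at most like $e^{\lambda t}$, we show that the number of excitations grows at most like $e^{2\lambda t}$. Quantum fluctuations can become macroscopic at the time $T_N=(2\lambda)^{-1}\log N$. We prove that, up to times $T_N+O(1)$, the reduced densities are given by the Gross--Pitaevskii equation with random initial data. This is the truncated Wigner approximation. For unstable stationary states with semisimple leading eigenvalues, we show that the condensate fragments at time $T_N$ into an explicit mixture of solutions on the unstable manifold.
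\end{abstract}

\section{Introduction}

The dynamics of Bose--Einstein condensates is one of the best understood examples of an effective evolution arising from many-body quantum mechanics. The condensate follows a nonlinear Schr\"odinger equation, and the few particles outside of it form a quantum field with an approximately quadratic generator. This paper is about the time at which this picture breaks down, and about what replaces it.

Let $\bT=\bR^3/\mathbb Z^3$. On the bosonic Fock space $\mathfrak F=\bigoplus_{n\ge0}L^2_s(\bT^n)$, with vacuum $\Omega$ and number operator $\hN=\int a_x^*a_x\,dx$, we consider
\begin{equation}\label{eq:H}
\cH_N=\int a_x^*\,h\,a_x\,dx+\frac12\int V_N(x-y)\,a_x^*a_y^*a_ya_x\,dxdy,\qquad V_N(x)=N^2V(Nx).
\end{equation}
Here $h=-\Delta-\mu$, and the constant $\mu\in\bR$ only fixes a gauge. The potential $V\ge0$ is bounded, radial, compactly supported and not zero. Let $f$ solve $(-\Delta+V/2)f=0$ with $f\to1$ at infinity. Then $g=\int Vf$ equals $8\pi\mathfrak a$, where $\mathfrak a$ is the scattering length.

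A condensate with orbital $\ph_0$, $\|\ph_0\|_2=1$, is described by
\[
\Psi_N=W(\sqrt N\ph_0)\Phi_N,\qquad W(u)=e^{a^*(u)-a(u)},
\]
where the unit vector $\Phi_N$ is the state of the fluctuations. We set $\Psi_{N,t}=e^{-it\cH_N}\Psi_N$ and write $\la X\ra_t=\la\Psi_{N,t},X\Psi_{N,t}\ra$. The reduced densities are normalized sector by sector:
\[
\gamma^{(k)}_{N,t}=\sum_{n\ge k}\tr_{k+1,\dots,n}|\Psi^{(n)}_{N,t}\ra\la\Psi^{(n)}_{N,t}| .
\]
Let $P_\psi$ denote the orthogonal projection onto $\psi$. For fixed $t$ and $N\to\infty$ one has $\gamma^{(k)}_{N,t}\to P_{\ph_t}^{\otimes k}$, where $\ph_t$ solves the Gross--Pitaevskii equation
\begin{equation}\label{eq:GP}
i\partial_t\ph_t=h\ph_t+g|\ph_t|^2\ph_t .
\end{equation}
Results of this kind were first proved by Erd\H os, Schlein and Yau \cite{ESY}, and by a different method by Pickl \cite{P}. Rates of convergence were obtained in \cite{BdOS,BS,BK}.

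The fluctuations around the condensate were first analyzed in the mean-field regime \cite{Hepp,GV,RS,GMM,LNS}, where expansions to all orders are available \cite{BPPS}. For potentials $N^{3\beta-1}V(N^\beta x)$ and all $0<\beta<1$, Boccato, Cenatiempo and Schlein \cite{BCS} approximated the many-body state in norm by means of a quadratic fluctuation dynamics. The result was carried over to a fixed number of particles in \cite{BNNS}. Caraci, Oldenburg and Schlein \cite{COS} reached the case $\beta=1$ considered here.

The error bounds in these works grow exponentially or faster in time, with constants that are not explicit. Much better bounds are known in mean-field type regimes under additional assumptions such as dispersion; see \cite{DL}, the recent paper \cite{BBM}, and the work of Nam, Rademacher and Soffer described in \cite[Section 1.2]{F}. All these results concern times at which the fluctuations are too small to affect the limit of $\gamma^{(k)}_{N,t}$.

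This is not expected to remain true. Castin and Dum \cite{CD} predicted that a dynamical instability of \eqref{eq:GP} depletes the condensate exponentially fast. Fluctuations of relative size $N^{-1/2}$ should then be macroscopic after an Ehrenfest time of order $\log N$; see also \cite{HW}. To describe such times, physicists use the \emph{truncated Wigner approximation} \cite{Steel,SLC,NBG}. One adds to $\sqrt N\ph_0$ a Gaussian noise of half a particle per mode, up to a momentum cutoff, solves \eqref{eq:GP}, and averages over the noise. Our goal is to derive this prescription from \eqref{eq:H}, at times when it differs from the deterministic equation at leading order. To our knowledge this has not been done before for a continuum Bose gas, even in the mean-field regime.

The linearization of \eqref{eq:GP} around $\ph_t$ is the real-linear equation
\begin{equation}\label{eq:lin}
\partial_td=A_td,\qquad A_td=-i\big(hd+2g|\ph_t|^2d+g\ph_t^2\bar d\,\big).
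\end{equation}
We denote its propagator by $S(t,s)$ and make the following assumption.

\medskip\noindent
\textbf{(H)} \emph{The solution $\ph_t$, $t\ge0$, of \eqref{eq:GP} is normalized in $L^2$ and bounded in $H^{10}(\bT)$. There are $\lambda,C_0>0$ with $\|S(t,s)\|_{L^2\to L^2}\le C_0e^{\lambda(t-s)}$ for all $0\le s\le t$.}
\medskip

Every normalized solution that is bounded in $H^{10}$ satisfies (H) for some $\lambda$. The point of our results is that they hold with the same $\lambda$. We define
\[
T_N=\frac{\log N}{2\lambda}.
\]
For a smooth function $\phi$ we set
\[
\cE(\phi)=\la\phi,h\phi\ra+\tfrac g2\|\phi\|_4^4,\qquad \cE'(\phi)=h\phi+g|\phi|^2\phi,
\]
and we introduce the operators
\begin{equation}\label{eq:defs}
\begin{gathered}
\alpha_x=a_x-\sqrt N\phi(x),\qquad z_0(u)=\alpha(u)+\alpha^*(u),\qquad \cN=\int\alpha_x^*\alpha_x\,dx,\\
\cD=\cH_N-N\cE(\phi)-\sqrt N\,z_0(\cE'(\phi)).
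\end{gathered}
\end{equation}
Thus $\cN$ is the number of excitations of $\phi$, and $\cD$ is their energy. In an expectation $\la\cdot\ra_t$ these operators are always taken with $\phi=\ph_t$.

\begin{theorem}\label{thm:1}
Assume (H), and set $\Delta_N=|\la\cD\ra_0|+\la1+\cN+\cN^2/N\ra_0$. There is $C>0$ such that, for all large $N$, all initial data with $\Delta_N<\infty$ and all $t\ge0$,
\[
\la\cN\ra_t\le C\Delta_N\,e^{2\lambda t},\qquad 1-\la\ph_t,\gamma^{(1)}_{N,t}\ph_t\ra\le C\Delta_N\,\frac{e^{2\lambda t}}N .
\]
\end{theorem}

For data with the usual short scale correlations, $\Delta_N$ is bounded (see Lemma \ref{lm:data}). The condensate then survives as long as $T_N-t\to\infty$.

To go further, we must specify the initial fluctuations. We call a unit vector $\Phi\in\mathfrak F$ \emph{Gaussian} if
\[
\la\Phi,e^{i(a(u)+a^*(u))}\Phi\ra=e^{-q(u)/2}
\]
for a real quadratic form $q$ with $c\|u\|_2^2\le q(u)\le C\|u\|_2^2$. Examples are $\Omega$ and its images under Bogoliubov transformations, such as those used in \cite{BdOS,BCS}. The \emph{Wigner noise} of $\Phi$ is the centered Gaussian field $\xi$ with $\bE\,e^{2i\Re\la u,\xi\ra}=e^{-q(u)/2}$. It belongs to $H^{-2}(\bT)$ almost surely. For $\Phi=\Omega$, its Fourier coefficients are independent complex Gaussians with $\bE|\xi_p|^2=1/2$. We write $\pi_\Lambda$ for the projection onto momenta $|p|\le\Lambda$.

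\begin{theorem}\label{thm:2}
Assume (H). Let $\Phi_N\to\Phi$ in norm, where $\Phi$ is Gaussian with Wigner noise $\xi$. Let $\Lambda_N\to\infty$ with $\Lambda_N\le N^{1/40}$, and let $\chi^N_t$ solve \eqref{eq:GP} with the random initial datum
\[
\chi^N_0=\ph_0+N^{-1/2}\pi_{\Lambda_N}\xi .
\]
Then, for every $k\ge1$ and $s_0\in\bR$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\ \sup_{0\le t\le T_N+s_0}\ \tr\Big|\gamma^{(k)}_{N,t}-\bE\,P_{\chi^N_t}^{\otimes k}\Big|=0 .
\end{equation}
\end{theorem}

No assumption is made on the energy of the initial data. In particular, the theorem applies to the coherent state $W(\sqrt N\ph_0)\Omega$.

The next theorem shows that the noise cannot be omitted, and that the exponent in Theorem \ref{thm:1} is optimal. For a stationary solution, $A_t=A$ does not depend on time. By eigenvalues of $A$ we mean those of its complexification.

\begin{theorem}\label{thm:3}
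Let $\ph$ be smooth, with $\|\ph\|_2=1$ and $\cE'(\ph)=0$. Suppose that the largest real part $\lambda$ of an eigenvalue of $A$ is positive, and that the eigenvalues with real part $\lambda$ are semisimple. Let $\Pi$ be the associated real spectral projection and $E$ its range. Then $\dim E<\infty$, and $\ph_t\equiv\ph$ satisfies (H). For every $\zeta\in E$ there is a unique solution $\ph^\zeta_s$, $s\in\bR$, of \eqref{eq:GP} with
\[
\ph^\zeta_s=\ph+e^{sA}\zeta+O(e^{2\lambda s})\quad\text{in $H^6$, as }s\to-\infty .
\]
Let $\Phi_N$ and $\xi$ be as in Theorem \ref{thm:2}, and set $\zeta_N=e^{T_N(A-\lambda)}\Pi\xi$.
\begin{enumerate}
\item[i)] For every $k\ge1$, locally uniformly in $s\in\bR$,
\[
\tr\Big|\gamma^{(k)}_{N,T_N+s}-\bE\,P_{\ph^{\zeta_N}_s}^{\otimes k}\Big|\to0 .
\]
\item[ii)] If $t_N\ge0$ and $T_N-t_N\to\infty$, then $\gamma^{(1)}_{N,t_N}\to P_\ph$. In contrast, for every $s\in\bR$,
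\[
\limsup_{N\to\infty}\|\gamma^{(1)}_{N,T_N+s}\|_{\rm op}<1 .
\]
\item[iii)] For all sufficiently small $\mathfrak a>0$ and a suitable $\mu$, the assumptions are satisfied by a standing wave $\ph$ close to $\sqrt2\sin(2\pi x_1)$.
\end{enumerate}
\end{theorem}

If the leading eigenvalues are real, then $\zeta_N=\Pi\xi$, and the reduced densities converge. By ii), at time $T_N+s$ the gas is not completely condensed in any orbital. The wave in iii) describes two counterpropagating condensates. Colliding condensates are a standard application of the truncated Wigner method \cite{NBG}.

Our results are restricted to the torus and, as in \cite{BdOS,BCS}, to data in Fock space. We do not obtain a rate in \eqref{eq:main}, and we do not treat times $(1+\eps)T_N$.

The proof has two parts. The first is a Lyapunov functional for the fluctuations, which combines their energy with finitely many fields transported by the linearized flow. Its derivative is cubic in the fluctuations, and we control it by studying the resolvent of the functional. This gives Theorem \ref{thm:1}, and shows that the fluctuations evolve linearly up to time $T_N-S$, for large fixed $S$. In the second part we show that, on the remaining bounded interval, the system follows random solutions of \eqref{eq:GP}. A weak--strong stability estimate with the exact rate $\lambda$ joins the two regimes.

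Several ideas are borrowed. Absorbing the correlations into renormalized field operators follows \cite{P,Br,BBCO,BK}. Wigner measures and their Liouville equation were brought to many-body dynamics by Ammari and Nier \cite{AN1,AN2}. The limiting evolution on bounded intervals is essentially the Gross--Pitaevskii hierarchy of \cite{ESY}; we derive it again because we need it for mixtures, together with an energy inequality. Following a linear instability for a logarithmic time is a classical strategy \cite{GS}. It was used for classical particles in \cite{HKN}. For spreading at the Ehrenfest time in finite dimensions, see \cite{DBR}.

\section{The Fluctuations and Their Classical Approximation}

The operators $\alpha_x=W(\sqrt N\phi)a_xW^*(\sqrt N\phi)$ satisfy the canonical commutation relations. Hence
\[
\|\alpha^\sharp(u)\Psi\|\le\|u\|_2\|(\cN+1)^{1/2}\Psi\| .
\]
An operator $\int j(x,y)\alpha_x^\sharp\alpha_y^\sharp$ in normal order is bounded by $C\|j\|_2(\cN+1)$, both in norm and as a form. We use these bounds without comment.

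For time-dependent operators we set $DX_t=\partial_tX_t+i[\cH_N,X_t]$, so that $\frac d{dt}\la X_t\ra_t=\la DX_t\ra_t$. If $\phi$ solves \eqref{eq:GP}, then
\begin{equation}\label{eq:gen}
D\alpha_x=i[\cD,\alpha_x].
\end{equation}
In this sense $\cD$ generates the fluctuation dynamics.

Adjoints of real-linear maps refer to the scalar product $\Re\la\cdot,\cdot\ra$. A function $u_t$ solves the \emph{adjoint equation} $\partial_tu=-A_t^*u$ if and only if $iu_t$ solves \eqref{eq:lin}. Examples are $u_t=S(t',t)^*u$ and $u_t=i\partial_t\ph_t=\cE'(\ph_t)$.

To describe correlations, fix a smooth radial function $\vartheta$ that equals one for $|x|\le1$ and vanishes for $|x|\ge2$. Let $0<\ell\le1/8$, and let $N$ be so large that $V_N$ is supported in $|x|\le\ell$. For symmetric $m\in C^2(\bT^2)$ define
\[
f_N(x)=f(Nx),\qquad w(x)=(1-f_N(x))\vartheta(x/\ell),\qquad k[m](x,y)=Nw(x-y)m(x,y).
\]
The following lemma is proved in Appendix \ref{app:A}.

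\begin{lemma}\label{lm:scatt}
With $C$ independent of $N$ and $\ell$, the following statements hold.
\begin{enumerate}
\item[i)] We have $\sup_x\|k[m](x,\cdot)\|_2\le C\ell^{1/2}\|m\|_\infty$. The operator with kernel $\nabla_xk[m]$ has norm at most $C\|m\|_{C^1}$. With $\pi_\Lambda$ acting on $x$, $\|(1-\pi_\Lambda)k[m]\|_2\le C\Lambda^{-1/2}\|m\|_{C^1}$.
\item[ii)] There is $U\in C_c^\infty(\bR^3)$ with $\int U=g$ such that, with $U_\ell=\ell^{-3}U(\cdot/\ell)$,
\[
(h_x+h_y)k[m]=(NV_Nf_N-U_\ell)(x-y)\,m+r,\qquad\|r\|_2\le C\ell^{1/2}\|m\|_{C^2}.
\]
\item[iii)] We have $\|(NV_Nf_N)*F-gF\|_\infty\le CN^{-1}\|F\|_{C^1}$.
\end{enumerate}
\end{lemma}

We also need to know that high frequencies do not contribute to the growth of the linearized flow. This lemma and the next are proved in Appendix \ref{app:B}.

\begin{lemma}\label{lm:lin}
Assume (H). For $0\le s\le t$, the norms of $S(t,s)$ on $H^{-2}$ and $H^6$, and of $S(t,s)^*$ on $H^4$, are at most $Ce^{\lambda(t-s)}$. Moreover,
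\begin{equation}\label{eq:high}
\|S(t,0)d\|_{H^6}\le Ce^{\lambda t/2}\|d\|_{H^6}+Ce^{\lambda t}\|d\|_{H^{-2}} .
\end{equation}
\end{lemma}

Let $\chi^N$ be a sequence of $H^6$ solutions of \eqref{eq:GP}, depending measurably on $\xi$. We call it \emph{adapted} if, for every $s_0$ and almost every $\xi$, there is $K<\infty$ with the following two properties. For all large $N$,
\begin{equation}\label{eq:a}
\|\chi^N_t-\ph_t\|_{H^6}\le Ke^{\lambda(t-T_N)/2},\qquad0\le t\le T_N+s_0 .
\end{equation}
For every fixed $s\le0$, with $t=T_N+s$,
\begin{equation}\label{eq:b}
\limsup_{N\to\infty}\big\|\chi^N_t-\ph_t-N^{-1/2}S(t,0)\xi\big\|_{H^{-2}}\le Ke^{2\lambda s}.
\end{equation}

\begin{lemma}\label{lm:adapted}
\begin{enumerate}
\item[i)] The solutions $\chi^N$ of Theorem \ref{thm:2} are adapted.
\item[ii)] In the setting of Theorem \ref{thm:3}, $\dim E<\infty$ and (H) holds. The solutions $\ph^\zeta$ exist, are unique, and depend continuously on $\zeta$. The sequence $\chi^N_t=\ph^{\zeta_N}_{t-T_N}$ is adapted.
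\end{enumerate}
\end{lemma}

Our last two theorems follow from the next proposition.

\begin{prop}\label{prop:main}
Assume (H), and let $\Phi_N\to\Phi$ with $\Phi$ Gaussian. Then \eqref{eq:main} holds for every adapted sequence $\chi^N$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:2} and \ref{thm:3}]
Theorem \ref{thm:2} and Theorem \ref{thm:3} i) follow at once from Lemma \ref{lm:adapted} and Proposition \ref{prop:main}. So does the first claim in ii), in view of \eqref{eq:a}.

Suppose that the second claim in ii) fails for some $s$. The group $e^{t(A-\lambda)}|_E$ is relatively compact in $GL(E)$. Along a subsequence, $\zeta_N$ therefore converges to a nondegenerate Gaussian vector $\zeta\in E$, and $\bE P_{\ph^\zeta_s}$ has norm one. This means that $P_{\ph_s^\zeta}$ is almost surely constant. By continuity it is constant on $E$, and hence equal to $P_{\ph^0_s}=P_\ph$. Thus every $\ph^\zeta_s$ is a unimodular multiple of $\ph$, and $\ph^\zeta$ is stationary. This contradicts its asymptotics when $\zeta\ne0$.

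Part iii) is proved in Appendix \ref{app:C}.
\end{proof}

It remains to prove Theorem \ref{thm:1} and Proposition \ref{prop:main}. We do so in the next three sections.

\section{Estimates on the Generator}

In this section $\phi\in H^6$. Constants may depend on $\ell$ and on a bound for $\|\phi\|_{H^6}$, unless stated otherwise. We write $\la X\ra$ for the expectation in an arbitrary vector. We omit integration variables, and the argument $x-y$ of $V_N$, $f_N$, $w$ and $U_\ell$.

\subsection{Analysis of $\cD$}

Let $k=k[\phi\otimes\phi]$, and define
\begin{gather*}
b_x=\alpha_x+\int k(x,y)\alpha_y^*\,dy,\qquad \Gamma_{xy}=a_xa_y-Nf_N(x-y)\phi(x)\phi(y),\\
\cK=\int\nabla b_x^*\cdot\nabla b_x,\qquad\cV=\frac12\int V_N\,\Gamma_{xy}^*\Gamma_{xy}.
\end{gather*}
With $\beta_{xy}=\phi(x)\alpha_y+\phi(y)\alpha_x$, we have on the support of $V_N$
\begin{equation}\label{eq:Gamma}
\Gamma_{xy}=\alpha_x\alpha_y+k(x,y)+\sqrt N\beta_{xy}.
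\end{equation}

\begin{prop}\label{prop:D}
We have $\pm(\cD-\cK-\cV)\le C(\cN+1)$.
\end{prop}

\begin{proof}
We write $\simeq$ for equality up to terms bounded by $C(\cN+1)$, and $\phi\phi$ for $\phi(x)\phi(y)$. Expand $\cK$ and integrate by parts. Lemma \ref{lm:scatt} i), ii) and the symmetry of $k$ give
\[
\begin{split}
\cK&\simeq\int\nabla\alpha_x^*\cdot\nabla\alpha_x+2\Re\int\overline{(-\Delta_xk)}\,\alpha_x\alpha_y+\la k,-\Delta_xk\ra\\
&\simeq\int\alpha_x^*h\alpha_x+N\Re\int V_Nf_N\,\overline{\phi\phi}\,\alpha_x\alpha_y+\frac{N^2}2\int V_Nf_Nw\,|\phi\phi|^2 .
\end{split}
\]
In the interaction we insert $a_xa_y=Nf_N\phi\phi+\Gamma_{xy}$ and use \eqref{eq:Gamma} in the cross term. The result is
\[
\cV+N^2\int V_N\Big(\frac{f_N^2}2+f_Nw\Big)|\phi\phi|^2+N\Re\int V_Nf_N\,\overline{\phi\phi}\,\big(\alpha_x\alpha_y+\sqrt N\beta_{xy}\big).
\]
Moreover,
\[
\int a_x^*ha_x=N\la\phi,h\phi\ra+\sqrt Nz_0(h\phi)+\int\alpha_x^*h\alpha_x .
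\]
Since $f_N+w=1$ on the support of $V_N$, we conclude that
\[
\cH_N\simeq\cK+\cV+N\la\phi,h\phi\ra+\frac{N^2}2\int V_Nf_N|\phi\phi|^2+\sqrt Nz_0\big(h\phi+(NV_Nf_N*|\phi|^2)\phi\big).
\]
The claim follows from Lemma \ref{lm:scatt} iii).
\end{proof}

We now set
\[
\cG_0=1+\cN+\cN^2/N,\qquad\cG=\cD+C_*\cG_0,\qquad\cM=(\hN-N)^2/N .
\]
The constant $C_*$ is chosen so that $\cG\ge\cK+\cV+\cG_0$ for $\ell=1/8$. Then $\pm\cD\le C\cG$. If $\|\phi\|_2=1$, we have $\hN-N=\cN+\sqrt Nz_0(\phi)$. Therefore
\begin{equation}\label{eq:M}
\cM\le C\cG_0,\qquad\cN^2/N\le2\cM+8\cN+4 .
\end{equation}
Note that $\cM$ is conserved.

\subsection{Analysis of the fields}

The commutator of $\alpha(u)$ with $\cD$ contains a term that is linear in $\Gamma_{xy}$ and is not small. We remove it by a quadratic correction. For $u\in H^4$ let
\begin{gather*}
m_u(x,y)=\tfrac12\big(u(x)\phi(y)+u(y)\phi(x)\big),\qquad Y(u)=\int\overline{k[m_u]}\,\alpha_x\alpha_y,\\
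z(u)=z_0(u)-N^{-1/2}\big(Y(u)+Y(u)^*\big).
\end{gather*}
The length $\ell$ used in $Y(u)$ may differ from the one used in $\cK$. By Lemma \ref{lm:scatt} i), with $C$ independent of $\ell$,
\begin{equation}\label{eq:zz0}
\begin{gathered}
z(u)^2\le C\|u\|_\infty^2\cG_0,\qquad\big(z(u)-z_0(u)\big)^2\le C\ell\|u\|^2_\infty\cG_0,\\
\pm\big(z(u)-z_0(u)\big)\le CN^{-1/2}\|u\|_\infty(\cN+1).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:z}
Let $\|\phi\|_2=1$.
\begin{enumerate}
\item[i)] If $\phi$ solves \eqref{eq:GP} and $u_t$ solves the associated adjoint equation, then $Dz(u_t)=N^{-1/2}\varrho(u_t)$, where
\[
|\la\varrho(u_t)\ra|\le C\|u_t\|_{H^4}\la\cG\ra^{1/2}\la\cG_0\ra^{1/2}.
\]
\item[ii)] Let $\|u\|_{H^4},\|u'\|_{H^4}\le1$, and let $X$ be one of $\cD$, $\cG$, $\cM$, $Y(u')+Y(u')^*$ and $z(u')^2$. Then $\pm i[X,z(u)]\le C\cG$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\|u\|_{H^4}\le1$. We write $X\equiv X'$ if
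\[
|\la X-X'\ra|\le CN^{-1/2}\la\cG\ra^{1/2}\la\cG_0\ra^{1/2}.
\]
We have $[\alpha_x,\cD]=h\alpha_x+I_x$, where $I_x=\int V_Na_y^*a_xa_y\,dy-\sqrt Ng|\phi|^2\phi(x)$. By Lemma \ref{lm:scatt} iii),
\begin{equation}\label{eq:I}
I_x=\iota(x)+\int V_N\Big(Nf_N\,\phi(x)\phi(y)\,\alpha_y^*+\sqrt N\,\overline{\phi(y)}\,\Gamma_{xy}+\alpha_y^*\Gamma_{xy}\Big)dy,
\end{equation}
with a function $\iota$ satisfying $\|\iota\|_\infty\le CN^{-1/2}$. Since $\int V_N=C/N$, Cauchy--Schwarz gives
\[
\Big|\int V_N\,\overline{u(x)}\,\la\alpha_y^*\Gamma_{xy}\ra\Big|\le CN^{-1/2}\la\cN\ra^{1/2}\la\cV\ra^{1/2}.
\]
Hence
\begin{equation}\label{eq:c1}
[\alpha(u),\cD]\equiv\int\bar u\,(h\alpha+g\phi^2\alpha^*)+\sqrt N\int V_N\overline{m_u}\,\Gamma_{xy}.
\end{equation}

Next we commute $Y(u)$ with $\cD$. We use $[\alpha_x,I_y]=V_N(x-y)a_xa_y$ and Lemma \ref{lm:scatt} ii). With $\kappa_x=\int\overline{k[m_u](x,y)}\,\alpha_y\,dy$, we find
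\begin{equation}\label{eq:c2}
N^{-1/2}[Y(u),\cD]\equiv\sqrt N\int V_N\overline{m_u}\,\big(f_N\alpha_x\alpha_y+w\,a_xa_y\big)+2N^{-1/2}\int I_x\kappa_x\,dx .
\end{equation}
The last term is $\equiv0$. Indeed, $\kappa_x$ annihilates a function whose $L^2$ norm is bounded uniformly in $x$, and it commutes with $\Gamma_{xy}$. The first two terms in \eqref{eq:I} thus contribute at most $C\la\cN+1\ra$ to $\int\la I_x\kappa_x\ra$. In a vector $\Psi$, the other two contribute at most
\[
C\int V_N\Big(\sqrt N\|\kappa_x^*\Psi\|+\|\kappa_x^*\alpha_y\Psi\|\Big)\|\Gamma_{xy}\Psi\|\le C\la\cG_0\ra^{1/2}\la\cV\ra^{1/2}.
\]

On the support of $V_N$,
\[
f_N\alpha_x\alpha_y+w\,a_xa_y=\Gamma_{xy}-\sqrt Nf_N\beta_{xy}.
\]
When we subtract \eqref{eq:c2} from \eqref{eq:c1}, the terms with $\Gamma_{xy}$ therefore cancel. Applying Lemma \ref{lm:scatt} iii) to the term with $\beta_{xy}$, we obtain
\begin{equation}\label{eq:c3}
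[\alpha(u)-N^{-1/2}Y(u),\cD]\equiv\int\bar u\,\big(h\alpha+2g|\phi|^2\alpha+g\phi^2\alpha^*\big).
\end{equation}

To prove i), we combine \eqref{eq:gen}, \eqref{eq:c3} and the adjoint of \eqref{eq:c3}. The linear terms cancel against $z_0(\partial_tu)$, by the adjoint equation. The time derivative of $k[m_u]$ is bounded in $L^2$, so it contributes a term $\equiv0$.

For $X=\cD$, ii) follows from \eqref{eq:c3}. If $X=\cN$ or $X=Y(u')+Y(u')^*$, the commutator is a linear operator plus $N^{-1/2}$ times a quadratic one. It is bounded by $C(\cN+1)$. Finally, let $Z$ be one of $z(u')$, $N^{-1/2}\cN$ and $N^{-1/2}(\hN-N)$. Each is a linear operator plus $N^{-1/2}$ times a quadratic one, and so
\[
\|Z\Psi\|+\|[Z,z(u)]\Psi\|\le C\|\cG_0^{1/2}\Psi\| .
\]
This gives $\pm i[Z^2,z(u)]\le C\cG_0$ and covers the remaining cases.
\end{proof}

Finitely many fields suffice to control $\cN$, up to a small fraction of the energy.

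\begin{lemma}\label{lm:low}
For every $\eps>0$ there are trigonometric polynomials $e_1,\dots,e_n$ and numbers $\ell,\delta>0$ with the following property. If $\|u_j-e_j\|_\infty\le\delta$ and $z$ is defined with this $\ell$, then
\[
\cN\le\eps\,\cG+\sum_{j=1}^nz(u_j)^2 .
\]
\end{lemma}

\begin{proof}
Write $\alpha_x=b_x-\int k(x,y)\alpha_y^*\,dy$. By Lemma \ref{lm:scatt} i), the number of excitations with $|p|>\Lambda$ is at most $2\Lambda^{-2}\cK+C\Lambda^{-1}(\cN+1)$. This is at most $\eps\cG/2$ if $\Lambda$ is large.

Let the $e_j$ be the functions $e^{ipx}$ and $ie^{ipx}$ with $|p|\le\Lambda$. By \eqref{eq:zz0}, the number of excitations with $|p|\le\Lambda$ is at most
\[
\frac14\sum_jz_0(e_j)^2\le\sum_jz(u_j)^2+Cn(\delta^2+\ell)\cG_0 .
\]
It remains to choose $\delta$ and $\ell$ small.
\end{proof}

\subsection{Initial data with bounded excitation energy}

\begin{lemma}\label{lm:data}
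Let $\Phi\in\mathfrak F$ be a unit vector and let $\eps>0$. For large $N$ there are unit vectors $\Phi_N^\eps$ with $\|\Phi^\eps_N-\Phi\|\le\eps$ such that $\la\cG\ra\le C_\eps$ in the states $W(\sqrt N\phi)\Phi_N^\eps$.
\end{lemma}

\begin{proof}
We conjugate with $W(\sqrt N\phi)$, so that $\alpha_x$ becomes $a_x$. Approximate $\Phi$ by $\mathsf p\,\Omega$, where $\mathsf p$ is a polynomial in finitely many operators $a^*(e^{ipx})$. Let
\[
\Theta=\exp\Big(-\frac12\int k(x,y)a_x^*a_y^*\Big)\Omega .
\]
The $n$-th term of this series has norm at most $\|k\|_2^n\le(C\ell^{1/2})^n$. For small $\ell$, the vector $\mathsf p\,\Theta$ is therefore close to $\mathsf p\,\Omega$, and it has bounded moments of $\cN$. Both statements are uniform in $N$.

We have
\[
b_x\Theta=0,\qquad\big(a_xa_y+k(x,y)\big)\Theta=a^*(k(x,\cdot))\,a^*(k(y,\cdot))\,\Theta .
\]
Thus $\nabla b_x\mathsf p\Theta=[\nabla a_x,\mathsf p]\Theta$ and $(a_xa_y+k(x,y))\mathsf p\Theta$ are bounded uniformly in $x$, $y$ and $N$. By \eqref{eq:Gamma}, $\la\cK+\cV\ra$ is bounded. We apply Proposition \ref{prop:D} with this $\ell$, and normalize $\mathsf p\Theta$.
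\end{proof}

For $\mathsf p=1$, the normalized vectors $\Theta$ converge to a Gaussian vector as $N\to\infty$. There are thus data to which Theorems \ref{thm:1} and \ref{thm:3} both apply, with $\Delta_N$ bounded.

\section{Growth of the Excitations at the Linear Rate}\label{sec:growth}

In this section we assume (H) and take $\phi=\ph_t$.

We first comment on domains. For fixed $N$, the energy-type operators below are multiples of $\cK_0=d\Gamma(-\Delta)$ plus terms that are bounded by $C_N(\hN+1)^2$ and change $\hN$ by at most four. The form of $\cG$ is equivalent to that of $\cK_0+\hN^2+1$. We compute on the form core $\cS$ of vectors $\Psi$ with $\hN^j(1+\cK_0)\Psi\in\mathfrak F$ for all $j$.

The space $\cS$ is invariant under $e^{-it\cH_N}$. It is invariant under $z(u)$ and $e^{iz(u)}$, because the kernels are in $H^2$. It is also invariant under $(1+\cQ/N)^{-1}$, for the operator $\cQ$ defined below. To see this, conjugate $\cQ$ with the weight $\min(\hN+n_0,n_1)^j$. This changes its form by a relative amount $O(1/n_0)$, uniformly in $n_1$. Take $n_0$ large and let $n_1\to\infty$.

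Theorem \ref{thm:1} is contained in the following statement.

\begin{theorem}\label{thm:G}
For all $t\ge0$, we have $\la\cG\ra_t\le Ce^{2\lambda t}\la\cG\ra_0$.
\end{theorem}

\begin{proof}
\emph{Step 1: the energy.} Let $\lambda'=9\lambda/10$. With $\ell=1/8$, set
\[
\widetilde\cD=\cH_N-N\cE(\ph_0)-\sqrt N\,z(i\partial_t\ph_t).
\]
It differs from $\cD$ by $Y+Y^*$, with $Y=Y(i\partial_t\ph_t)$. Hence $\widetilde\cD\ge\cG-C\cG_0$. Since $i\partial_t\ph_t$ solves the adjoint equation, Proposition \ref{prop:z} gives $D\widetilde\cD\le\lambda'\cG+C\cG_0$.

Let $\cB=\widetilde\cD+C_1\cM$. By \eqref{eq:M} and $D\cM=0$, we can choose $C_1$, and then $C_2$, so that
\begin{equation}\label{eq:B}
\cG-C_2(\cN+1)\le\cB\le C\cG,\qquad D\cB-2\lambda'\cB\le-\lambda'\cG+C_2(\cN+1).
\end{equation}

\emph{Step 2: the Lyapunov functional.} Apply Lemma \ref{lm:low} with $\eps=\min(1,\lambda')/(2C_2)$. For $t'\ge t$, define
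\[
Z(t',t)=1+\sum_jz\big(S(t',t)^*e_j\big)^2 .
\]
There is $0<\tau\le1$, independent of $t$, such that $\|S(t',t)^*e_j-e_j\|_\infty\le\delta$ for $t\le t'\le t+\tau$. For these $t'$,
\begin{equation}\label{eq:Z}
C_2(\cN+1)\le\tfrac12\min(1,\lambda')\,\cG+C_2Z(t',t).
\end{equation}

Fix a final time $t_1$. Let $M(t)=e^{2\lambda(t_1-t)}$, $\omega(t)=e^{2\lambda'(t_1-t)}=M(t)^{9/10}$ and $C_3=C_2e^{2\lambda'}/\tau$. For $0\le t\le t_1$ we define
\[
\cQ=\omega(t)\,\cB+C_3\int_t^{t_1+1}\omega(t')Z(t',t)\,dt' .
\]
By Lemma \ref{lm:lin} and $\lambda'<\lambda$,
\[
\int_t^{t_1+1}\omega(t')\|S(t',t)^*e_j\|_{H^4}^2\,dt'\le CM(t).
\]
Together with \eqref{eq:B}, \eqref{eq:Z} and Proposition \ref{prop:z} ii), this shows that
\begin{equation}\label{eq:Q}
\tfrac12\omega\,\cG\le\cQ\le CM\cG,\qquad\pm i[\cQ,z(u)]\le CM\cG\quad\text{for }\|u\|_{H^4}\le1 .
\end{equation}

We now differentiate. With $u_j=S(t',t)^*e_j$,
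\[
D\cQ=\omega\big(D\cB-2\lambda'\cB-C_3Z(t,t)\big)+\frac{C_3}{\sqrt N}\int_t^{t_1+1}\omega(t')\sum_j\big(z(u_j)\varrho(u_j)+\varrho(u_j)z(u_j)\big)\,dt' .
\]
The first term is nonpositive, by \eqref{eq:B} and \eqref{eq:Z}. Since $\pm\varrho(u)\le C\|u\|_{H^4}\cG$, we obtain for $\Xi\in\cS$
\begin{equation}\label{eq:DQ}
\la\Xi,(D\cQ)\Xi\ra\le CN^{-1/2}M\,\|\cG^{1/2}\Xi\|\sup_{\|u\|_{H^4}\le1}\|\cG^{1/2}z(u)\Xi\| .
\end{equation}

To estimate the supremum, write $z=z(u)$ and $x=\|\cQ^{1/2}z\Xi\|$. By \eqref{eq:zz0} and \eqref{eq:Q},
\[
x^2=\la z^2\Xi,\cQ\Xi\ra+\la z\Xi,[\cQ,z]\Xi\ra\le C\omega^{-1/2}x\,\|\cQ\Xi\|+CM\omega^{-1}x\,\|\cQ^{1/2}\Xi\| .
\]
Since $\cQ\ge\omega/2$, we have $\|\cQ^{1/2}\Xi\|\le C\omega^{-1/2}\|\cQ\Xi\|$. Hence $x\le CM\omega^{-3/2}\|\cQ\Xi\|$, and
\[
\|\cG^{1/2}z\Xi\|\le CM\omega^{-2}\|\cQ\Xi\| .
\]
We insert this in \eqref{eq:DQ} and use $M^2\omega^{-5/2}=M^{-1/4}$. The result is
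\begin{equation}\label{eq:DQ2}
\la\Xi,(D\cQ)\Xi\ra\le CN^{-1/2}M^{-1/4}\,\|\cQ\Xi\|\,\|\cQ^{1/2}\Xi\| .
\end{equation}

\emph{Step 3: the resolvent.} The right side of \eqref{eq:DQ2} is of higher order in $\cQ$, so we cannot apply Gronwall's lemma to $\la\cQ\ra_t$. Instead, let
\[
R=(1+\cQ/N)^{-1},\qquad y(t)=\la1-R\ra_t .
\]
Then $DR=-N^{-1}R(D\cQ)R$. We apply \eqref{eq:DQ2} to $\Xi=R\Psi_{N,t}$. Since
\[
\|\cQ\Xi\|^2=N^2\la(1-R)^2\ra_t\le N^2y,\qquad\|\cQ^{1/2}\Xi\|^2=N\la R(1-R)\ra_t\le Ny,
\]
we find
\[
y'(t)\le Ce^{-\lambda(t_1-t)/2}\,y(t).
\]
The coefficient is integrable, uniformly in $t_1$. Therefore
\[
Ny(t_1)\le CNy(0)\le C\la\cQ\ra_0\le Ce^{2\lambda t_1}\la\cG\ra_0 .
\]
At time $t_1$ we have $\cQ\ge\cN/2$. The function $x\mapsto x/(1+x/N)$ is operator monotone, so
\[
\Big\la\frac{\cN}{1+\cN/N}\Big\ra_{t_1}\le Ce^{2\lambda t_1}\la\cG\ra_0 .
\]

\emph{Step 4: conclusion.} For $x\ge0$ we have $x\le x^2/(16N)+Cx/(1+x/N)$. By \eqref{eq:M},
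\[
\cN\le C(\cM+1)+\frac{C\cN}{1+\cN/N}.
\]
Since $\cM$ is conserved and $t_1$ was arbitrary, $\la\cN\ra_t\le Ce^{2\lambda t}\la\cG\ra_0$ for all $t\ge0$.

By \eqref{eq:B}, $\frac d{dt}\la\cB\ra_t\le2\lambda'\la\cB\ra_t+C_2\la\cN+1\ra_t$. As $\lambda'<\lambda$, the same bound follows for $\la\cB\ra_t$, and then for $\la\cG\ra_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The first bound holds because $\cN\le\cG$ and $\la\cG\ra_0\le C\Delta_N$. The number of particles orthogonal to $\ph_t$ is at most $\cN$. Moreover, the probability that $\hN<N/2$ is at most $4\la\cM\ra_0/N$. Hence
\[
1-\la\ph_t,\gamma^{(1)}_{N,t}\ph_t\ra\le\frac2N\la\cN\ra_t+\frac4N\la\cM\ra_0 . \qedhere
\]
\end{proof}

We can now show that the fluctuations evolve linearly for as long as they are small compared with the condensate.

\begin{prop}\label{prop:clt}
Suppose that $\la\cG\ra_0$ is bounded uniformly in $N$. For $u\in H^4$ and $t_1\ge0$, set $u_0=e^{-\lambda t_1}S(t_1,0)^*u$. Then
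\begin{align}
\Big|\big\la e^{iz_0(e^{-\lambda t_1}u)}\big\ra_{t_1}-\big\la\Phi_N,e^{i(a(u_0)+a^*(u_0))}\Phi_N\big\ra\Big|&\le C_u\,e^{\lambda(t_1-T_N)},\label{eq:clt}\\
1-\Re\big\la e^{iz_0(e^{-\lambda t_1}u)}\big\ra_{t_1}&\le C\|u\|_2^2 .\label{eq:tight}
\end{align}
\end{prop}

\begin{proof}
The bound \eqref{eq:tight} follows from $1-\cos x\le x^2/2$ and Theorem \ref{thm:G}.

Let $u_t=e^{-\lambda t_1}S(t_1,t)^*u$, so that $\|u_t\|_{H^4}\le C_ue^{-\lambda t}$. Write $z=z(u_t)$. By Proposition \ref{prop:z} ii) and Gronwall's lemma, $e^{-i\theta z}\cG e^{i\theta z}\le C_u\cG$ for $|\theta|\le1$. By Proposition \ref{prop:z} i) and Theorem \ref{thm:G},
\[
\Big|\frac d{dt}\la e^{iz}\ra_t\Big|=\frac1{\sqrt N}\Big|\int_0^1\big\la e^{i\theta z}\varrho(u_t)e^{i(1-\theta)z}\big\ra_t\,d\theta\Big|\le\frac{C_ue^{-\lambda t}}{\sqrt N}\la\cG\ra_t\le\frac{C_ue^{\lambda t}}{\sqrt N}.
\]
Duhamel's formula and the last bound in \eqref{eq:zz0} show in the same way that
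\[
|\la e^{iz}-e^{iz_0(u_t)}\ra_t|\le C_uN^{-1/2}e^{\lambda t}.
\]
We integrate from $0$ to $t_1$ and use $N^{-1/2}=e^{-\lambda T_N}$.
\end{proof}

\section{Comparison with the Random Classical Dynamics}

Let $\cE_*=\cE(\ph_0)$. We first check that the mass and the energy per particle are deterministic in the limit.

\begin{lemma}\label{lm:conc}
If $\Phi_N$ converges in norm, then $\hN/N\to1$ and $\cH_N/N\to\cE_*$ in probability in the states $\Psi_N$.
\end{lemma}

\begin{proof}
The claim is stable under approximation in norm. By Lemma \ref{lm:data} we may thus assume $\la\cG\ra_0\le C$. The first statement then follows from \eqref{eq:M}.

For the second, take $\phi=\ph_0$ and write
\[
X=\cH_N/N-\cE_*=N^{-1}\cD+N^{-1/2}z_0(\cE'(\ph_0)).
\]
We have $\cG\le\cH_N+C(\cM+N)$, and the right side is conserved. Hence $\|\cG^{1/2}e^{-i\theta X}\Psi_N\|^2\le CN$ for all $\theta$. It follows that
\[
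|\la\Psi_N,Xe^{-i\theta X}\Psi_N\ra|\le CN^{-1/2}.
\]
The characteristic function of $X$ therefore tends to one.
\end{proof}

\subsection{The limiting measures}

Let $\cX$ be the set of all $\psi\in H^1$ with $\|\psi\|_2=1$ such that, for every $\phi\in H^6$,
\begin{equation}\label{eq:X}
\tfrac12\|\nabla(\psi-\phi)\|_2^2\le\cE_*-\cE(\phi)-2\Re\la\cE'(\phi),\psi-\phi\ra+C(\phi)\|\psi-\phi\|_2^2 .
\end{equation}
Here $C(\phi)$ is a continuous function of $\|\phi\|_{H^6}$, fixed in the proof below. Taking $\phi=0$, we see that $\cX$ is bounded in $H^1$. It is closed in $L^2$, and hence compact.

\begin{prop}\label{prop:wigner}
Let $\Phi_N$ converge in norm. Every subsequence has a further subsequence for which there are probability measures $\nu_s$ on $\cX$, $s\in\bR$, with the following properties. Locally uniformly in $s$,
\[
\big\la e^{i(a(u)+a^*(u))/\sqrt N}\big\ra_{T_N+s}\to\int e^{2i\Re\la u,\psi\ra}d\nu_s,\qquad\gamma^{(k)}_{N,T_N+s}\to\int P_\psi^{\otimes k}d\nu_s ,
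\]
the latter in trace norm. On every compact interval, $\nu_s$ is the law at time $s$ of a random weak solution of \eqref{eq:GP} with values in $\cX$.
\end{prop}

\begin{proof}
By Lemma \ref{lm:conc}, we can choose $\delta_N\to0$ so that restricting to
\[
|\hN/N-1|\le\delta_N,\qquad|\cH_N/N-\cE_*|\le\delta_N
\]
changes $\Psi_N$ by $o(1)$ in norm. Let $\Xi_s$ be the restricted and normalized state at time $T_N+s$. All vectors in this proof satisfy $\hN\le3N$. We measure them by
\[
\tn{\Xi}^2=\|\Xi\|^2+N^{-1}\la\Xi,(\cH_N+\mu\hN)\Xi\ra .
\]
Then $\tn{\Xi_s}\le C$.

\emph{Step 1: existence.} Let $\hat\psi(u)=N^{-1/2}a(u)$ and $\hat\psi_p=\hat\psi(e^{ipx})$. The letter $B$ denotes a polynomial in finitely many $\hat\psi_p$ and $\hat\psi_p^*$, and $B(\psi)$ is its commutative symbol. For trigonometric polynomials $u$,
\[
[\hat\psi(u),\cH_N]=\hat\psi(hu)+J(u),\qquad J(u)=N^{-1/2}\int V_N\,\overline{u(x)}\,a_y^*a_xa_y .
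\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:J}
|\la\Xi',J(u)\Xi\ra|\le C_uN^{-1/2}\|\hN^{1/2}\Xi'\|\,\tn{\Xi}.
\end{equation}
Commuting $\nabla a_x$ and $a_xa_y$ through $B$, and using \eqref{eq:J}, we find
\begin{equation}\label{eq:Bbd}
\tn{B\Xi}\le C_B\tn\Xi,\qquad|\la\Xi',[B,\cH_N]\Xi\ra|\le C_B\tn{\Xi'}\,\tn\Xi .
\end{equation}

The functions $s\mapsto\la\Xi_s,B\Xi_s\ra$ are thus uniformly Lipschitz. Along a subsequence they converge locally uniformly, for all $B$. The operators $\hat\psi_p,\hat\psi_p^*$ are bounded on our vectors and commute up to $1/N$. The limit is therefore a positive functional of the symbol, and it equals $\int B(\psi)\,d\nu_s$ for a probability measure $\nu_s$ on the unit ball of $L^2$. This is the Wigner measure of \cite{AN1}.

Momenta $|p|>\Lambda$ contribute at most $C\Lambda^{-2}$ to the expectation of $\hN/N$. Hence $\|\psi\|_2=1$ almost surely. The convergence of the Weyl operators follows by expanding the exponential. The reduced densities converge weakly and the trace is preserved, so they converge in trace norm.

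\emph{Step 2: the support.} By \eqref{eq:Bbd} and the energy restriction,
\[
\la B\Xi_s,\cH_NB\Xi_s\ra=N\cE_*\|B\Xi_s\|^2+o(N).
\]
By Lemma \ref{lm:scatt} i),
\[
\cK\ge\frac12\sum_{|p|\le\Lambda}p^2\alpha^*(e^{ipx})\alpha(e^{ipx})-C\cN-C_\Lambda ,
\]
where $C$ does not depend on $\Lambda$. We evaluate Proposition \ref{prop:D} in the vector $B\Xi_s$, divide by $N$, and pass to the limit. This gives \eqref{eq:X}, with $\pi_\Lambda\nabla$ in place of $\nabla$, integrated against $|B(\psi)|^2d\nu_s$. Since $B$ is arbitrary, the inequality holds almost surely. We let $\Lambda\to\infty$, and let $\phi$ run through a countable dense subset of $H^6$. It follows that $\nu_s(\cX)=1$.

\emph{Step 3: the interaction.} For smooth symmetric $m$, let
\[
\mathsf P(m)=\int V_N\,\overline m\,a_xa_y .
\]
We claim that, for $\theta\in C_c^\infty(\bR)$,
\begin{equation}\label{eq:pair}
\int\theta(s)\la B\Xi_s,\mathsf P(m)\Xi_s\ra\,ds\to g\int\theta(s)\int\overline{B(\psi)}\int_\bT\overline{m(x,x)}\,\psi(x)^2\,dx\,d\nu_s\,ds .
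\end{equation}

Let $Z=N^{-1}\int\overline{k[m]}\,a_xa_y$. It commutes with all annihilation operators, so $\tn{Z\Xi}\le C\ell^{1/2}\tn\Xi$. Let $\kappa_x=\int\overline{k[m](x,y)}\,a_y\,dy$. By Lemma \ref{lm:scatt} ii) and $f_N+w=1$,
\[
[Z,\cH_N]=\mathsf P(m)-\frac1N\int U_\ell\,\overline m\,a_xa_y+\frac1N\int\overline r\,a_xa_y+\frac2N\int V_N\,a_y^*\kappa_xa_xa_y .
\]
Between $\Xi'$ and $\Xi$, the third term is at most $C\ell^{1/2}\|\Xi'\|\|\Xi\|$. The fourth is at most
\[
\frac2N\int V_N\|\kappa_x^*a_y\Xi'\|\,\|a_xa_y\Xi\|\le C\ell^{1/2}\|\Xi'\|\,\tn\Xi .
\]
On the other hand,
\[
\la B\Xi_s,[Z,\cH_N]\Xi_s\ra=i\frac d{ds}\la B\Xi_s,Z\Xi_s\ra-\la\Xi_s,[B^*,\cH_N]Z\Xi_s\ra .
\]
After integration against $\theta$, the right side is $O(\ell^{1/2})$, by \eqref{eq:Bbd}.

Up to an error $O(\ell^{1/2})$, we may therefore replace $\mathsf P(m)$ in \eqref{eq:pair} by $N^{-1}\int U_\ell\,\overline m\,a_xa_y$. The kernel of this operator is in $L^2$ and does not depend on $N$. We can approximate it by polynomials in the $\hat\psi_p$ and let $N\to\infty$, which yields $\int U_\ell\,\overline m\,\psi(x)\psi(y)$. Letting $\ell\to0$ proves \eqref{eq:pair}.

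\emph{Step 4: the evolution.} In $J(u)$, split $a_y^*$ into momenta below and above $\Lambda$. As in \eqref{eq:J}, the high momenta contribute at most $C\Lambda^{-1}\tn{\Xi'}\,\tn\Xi$. The low momenta give $\sum_{|p|\le\Lambda}\hat\psi_p^*\,\mathsf P(m_p)$, where $m_p$ is the symmetrization of $u(x)e^{ipy}$.

Let $B$ be a normal ordered monomial. We expand $\frac d{ds}\la\Xi_s,B\Xi_s\ra$ by the Leibniz rule. Annihilation operators commute with $\mathsf P(m_p)$. Up to conjugation, every term containing $\mathsf P(m_p)$ thus has the form of the left side of \eqref{eq:pair}. In the limit, $J(u)$ is replaced by $g\la u,\overline{\pi_\Lambda\psi}\,\psi^2\ra$. This converges to $g\la u,|\psi|^2\psi\ra$ as $\Lambda\to\infty$, uniformly on $\cX$. We obtain the Liouville equation
\[
\frac d{ds}\int B\,d\nu_s=\int dB(\psi)\big[-i\cE'(\psi)\big]\,d\nu_s(\psi)
\]
in the sense of distributions. By approximation, it holds for all smooth functions of finitely many Fourier coefficients.

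We now use the superposition principle in $\bR^\infty$ \cite[Theorem 7.1]{AT}. It states the following. Suppose that a weakly continuous family of probability measures solves the continuity equation on a compact interval, tested against such functions, for a Borel vector field with integrable components. Then the measures are the marginals of a probability measure on absolutely continuous integral curves of that field.

Here the components are bounded on $\cX$. Almost every curve lies in $\cX$ at all rational times, and hence at all times, because $\cX$ is compact.
\end{proof}

\subsection{Stability at the linear rate}

The solutions found above are only known to be weak solutions. We compare them with smooth ones by means of \eqref{eq:X}. It is essential that the constants in the next lemma do not depend on the initial time $s_1$.

\begin{lemma}\label{lm:stab}
Given $K$ and $s_0$, there are $\delta_0,C>0$ with the following property. Let $\chi$ solve \eqref{eq:GP} on $[s_1,s_0]$, with $\|\chi_s\|_{H^6}\le K$. Suppose that its linearized propagator from $r$ to $s\ge r$ has norm at most $Ke^{\lambda(s-r)}$ on $H^{-2}$. Let $\psi$ be a weak solution with values in $\cX$. If $\delta\le\delta_0$ and
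\[
\|\psi_{s_1}-\chi_{s_1}\|_{H^{-2}}+|\cE(\chi)-\cE_*|\le\delta e^{\lambda s_1},
\]
then $\|\psi_s-\chi_s\|_{H^{-2}}\le C\delta e^{\lambda s}$ on $[s_1,s_0]$.
\end{lemma}

\begin{proof}
The difference $d=\psi-\chi$ is bounded in $H^1$. It solves the equation linearized around $\chi$, with a source $\mathsf r$ satisfying $|\mathsf r|\le C(|d|^2+|d|^3)$. We have
\[
\|d\|_3^3\le C\|d\|_2^{3/2}\|d\|_{H^1}^{3/2}\le C\|d\|_2^{3/2}\|d\|_{H^1}^{1/2}.
\]
By interpolation, for every $\eps>0$,
\[
\|\mathsf r\|_1\le\eps\|d\|_{H^1}^2+C_\eps\|d\|^2_{H^{-2}} .
\]

Let $\mathsf e=\cE_*-\cE(\chi)-2\Re\la\cE'(\chi),d\ra$. By \eqref{eq:X} and interpolation,
\[
\|d\|_{H^1}^2\le C\big(|\mathsf e|+\|d\|^2_{H^{-2}}\big).
\]
Since $\cE'(\chi)$ solves the adjoint equation, $\partial_s\mathsf e=-2\Re\la\cE'(\chi),\mathsf r\ra$. Using $L^1\subset H^{-2}$ and choosing $\eps$ small, we find
\[
|\partial_s\mathsf e|+\|\mathsf r\|_{H^{-2}}\le\tfrac\lambda2|\mathsf e|+C\|d\|_{H^{-2}}^2 .
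\]

Suppose that $\|d_r\|_{H^{-2}}\le L\delta e^{\lambda r}$ for $s_1\le r\le s$. Then, on this interval,
\[
|\mathsf e_r|+\|\mathsf r_r\|_{H^{-2}}\le C\delta e^{\lambda s_1}e^{\lambda(r-s_1)/2}+CL^2\delta^2e^{2\lambda r}.
\]
Duhamel's formula gives $\|d_s\|_{H^{-2}}\le C'(\delta+L^2\delta^2)e^{\lambda s}$, with $C'\ge1$ independent of $L$ and $s_1$. The lemma follows by continuity, with $L=3C'$ and $\delta_0=L^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

It suffices to prove \eqref{eq:main} along a subsequence as in Proposition \ref{prop:wigner}. By compactness, we may also assume that $\ph_{T_N+s}\to\phi_s$ in $H^6$ for every $s$.

We use repeatedly that replacing $\Phi_N$ by the vectors $\Phi_N^\eps$ of Lemma \ref{lm:data} changes the expectation of any contraction by at most $2\eps+o(1)$.

\emph{Step 1: early times.} Theorem \ref{thm:1}, applied to $\Phi_N^\eps$, gives
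\begin{equation}\label{eq:early}
\lim_{s_1\to-\infty}\limsup_{N\to\infty}\sup_{0\le t\le T_N+s_1}\tr\big|\gamma^{(k)}_{N,t}-P_{\ph_t}^{\otimes k}\big|=0 .
\end{equation}
By \eqref{eq:a}, the same holds with $\bE P^{\otimes k}_{\chi^N_t}$ in place of $\gamma^{(k)}_{N,t}$.

\emph{Step 2: matching.} For $s\le0$ and $t=T_N+s$, consider the random fields
\[
\mathsf X_s=e^{-\lambda s}(\psi-\phi_s),\qquad\mathsf X_{s,N}=e^{-\lambda t}S(t,0)\xi ,
\]
where $\psi$ has law $\nu_s$. By Proposition \ref{prop:wigner} and the definition of $\xi$,
\[
\bE e^{2i\Re\la u,\mathsf X_s\ra}=\lim_{N\to\infty}\big\la e^{iz_0(e^{-\lambda t}u)}\big\ra_t,\qquad\bE e^{2i\Re\la u,\mathsf X_{s,N}\ra}=\big\la\Phi,e^{i(a(u_0)+a^*(u_0))}\Phi\big\ra ,
\]
with $u_0=e^{-\lambda t}S(t,0)^*u$. We apply \eqref{eq:clt} to $\Phi_N^\eps$. For smooth $u$, this gives
\begin{equation}\label{eq:char}
\limsup_{N\to\infty}\big|\bE e^{2i\Re\la u,\mathsf X_s\ra}-\bE e^{2i\Re\la u,\mathsf X_{s,N}\ra}\big|\le C_{\eps,u}\,e^{\lambda s}+4\eps .
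\end{equation}

By \eqref{eq:tight} and (H), each of these fields $\mathsf X$ satisfies
\[
1-\Re\bE e^{2i\Re\la u,\mathsf X\ra}\le2\eps+C_\eps\|u\|_2^2 .
\]
We average this inequality over a Gaussian $u$ with the trace class covariance $\theta(1-\Delta)^{-7/4}$, $\theta>0$. The result is
\[
\bE\big[1-\exp(-c\theta\|\mathsf X\|^2_{H^{-7/4}})\big]\le2\eps+C_\eps\theta .
\]
Since $H^{-7/4}$ embeds compactly in $H^{-2}$, the fields are tight in $H^{-2}$, uniformly in $s$ and $N$.

Tightness and \eqref{eq:char} imply that the Prokhorov distance in $H^{-2}$ between the laws of $\mathsf X_s$ and $\mathsf X_{s,N}$ tends to zero, when first $N\to\infty$ and then $s\to-\infty$. Indeed, otherwise we could extract two different weak limits with the same characteristic function.

\emph{Step 3: the nonlinear stage.} Fix $\eps>0$. Choose $K_0$ so that \eqref{eq:a} and \eqref{eq:b} hold with $K\le K_0$, outside an event of probability $\eps$.

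On the good event, $\cE(\chi^N)\to\cE_*$. Moreover, \eqref{eq:a} shows that the linearizations around $\chi^N_t$ and $\ph_t$ differ by an operator whose norm on $H^{-2}$ has a bounded integral over $[0,T_N+s_0]$. By Lemma \ref{lm:lin} and Gronwall's lemma, $s\mapsto\chi^N_{T_N+s}$ satisfies the assumptions of Lemma \ref{lm:stab}. The constant there depends only on $K_0$ and $s_0$.

Let $0<\delta\le\min(\delta_0,\eps)$. Choose $s_1<s_0$ so negative that $K_0e^{\lambda s_1}<\delta/4$, and that the Prokhorov distance of Step 2 at $s_1$ is less than $\delta/4$ for large $N$. By Strassen's theorem \cite[Theorem 11.6.2]{Du}, there is a coupling with
\[
\|\mathsf X_{s_1}-\mathsf X_{s_1,N}\|_{H^{-2}}\le\delta/4
\]
outside an event of probability $\delta/4$. Using conditional distributions, we extend it to a coupling of $\xi$ with the random weak solution $\psi$ on $[s_1,s_0]$ from Proposition \ref{prop:wigner}.

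By \eqref{eq:b}, for large $N$ and with probability at least $1-3\eps$,
\[
\|\psi_{s_1}-\chi^N_{T_N+s_1}\|_{H^{-2}}+|\cE(\chi^N)-\cE_*|\le\delta e^{\lambda s_1}.
\]
On this event Lemma \ref{lm:stab} gives $\|\psi_s-\chi^N_{T_N+s}\|_{H^{-2}}\le C\delta$ on $[s_1,s_0]$. Both functions are bounded in $H^1$, so their distance in $L^2$ is at most $C\delta^{1/3}$. By Proposition \ref{prop:wigner},
\[
\limsup_{N\to\infty}\sup_{s_1\le s\le s_0}\tr\Big|\gamma^{(k)}_{N,T_N+s}-\bE P^{\otimes k}_{\chi^N_{T_N+s}}\Big|\le6\eps+C(K_0,s_0,k)\,\delta^{1/3}.
\]
We combine this with Step 1, and let $s_1\to-\infty$, then $\delta\to0$, and finally $\eps\to0$. \qed

\appendix

\section{Bounds on the Correlation Kernels}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lm:scatt}]
The scattering function satisfies $0\le1-f\le\mathfrak a/|x|$ and $|\nabla f|\le\mathfrak a/|x|^2$. Outside a ball containing the support of $V$, it equals $1-\mathfrak a/|x|$; see \cite[Appendix C]{LSSY}. Hence
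\[
|Nw(x)|\le C|x|^{-1}{\bf1}(|x|\le2\ell),\qquad|N\nabla w(x)|\le C|x|^{-2}{\bf1}(|x|\le2\ell).
\]
The first two claims in i) follow by integration and by the Schur test. For the third, split the kernel with the cutoff $\vartheta(\Lambda(x-y))$. The inner part has $L^2$ norm $O(\Lambda^{-1/2})$. The gradient of the outer part has $L^2$ norm $O(\Lambda^{1/2})$.

The scattering equation gives $-2N\Delta w=NV_Nf_N-U_\ell$. Here $U=2\mathfrak a\,\Delta(\vartheta/|x|)$ on $1\le|x|\le2$, and $U=0$ elsewhere. Integrating this identity shows that $\int U=g$. Thus ii) holds with
\[
r=-2N\nabla w\cdot(\nabla_x-\nabla_y)m+Nw\,(h_x+h_y)m .
\]
Since $m$ is symmetric, $|(\nabla_x-\nabla_y)m|\le C\|m\|_{C^2}|x-y|$. Therefore
\[
|r|\le C\|m\|_{C^2}|x-y|^{-1}{\bf1}(|x-y|\le2\ell),
\]
which gives the bound on $\|r\|_2$.

Finally, $NV_Nf_N$ is nonnegative, has integral $g$, and is supported in $|x|\le C/N$. This proves iii).
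\end{proof}

\section{Bounds for the Gross--Pitaevskii Flow}\label{app:B}

We use Bourgain's theorem \cite{Bo} that the defocusing cubic equation \eqref{eq:GP} is globally well posed in $H^\sigma(\bT)$ for $\sigma\ge1$. Solutions depend continuously on the data, and they are bounded on compact time intervals in terms of the initial norm.

\begin{proof}[Proof of Lemma \ref{lm:lin}]
Let $d$ solve \eqref{eq:lin}, let $\sigma\in\{2,4,6\}$, and set $v=(1-\Delta)^{\sigma/2}d$. Then $v$ solves \eqref{eq:lin} up to a source of $L^2$ norm $O(\|d\|_{H^{\sigma-1}})$. Up to errors $O(\|d\|_{H^\sigma}\|d\|_{H^{\sigma-1}})$, we have
\[
\frac d{dt}\|v\|_2^2=2g\Im\la v,\ph_t^2\bar v\ra,\qquad\frac d{dt}\Re\la(1-\Delta)^{-1}v,\ph_t^2\bar v\ra=-2\Im\la v,\ph_t^2\bar v\ra .
\]
For large $C$, the quantity
\[
F=\|v\|_2^2+g\Re\la(1-\Delta)^{-1}v,\ph_t^2\bar v\ra+C\|d\|_{H^{-2}}^2
\]
is equivalent to $\|d\|_{H^\sigma}^2$. By interpolation, $|F'|\le\eps F+C_\eps\|d\|^2_{H^{-2}}$ for every $\eps>0$. In both directions of time, this gives
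\begin{equation}\label{eq:LY}
\|d_t\|_{H^\sigma}^2\le Ce^{\eps|t-s|}\|d_s\|_{H^\sigma}^2+C_\eps\Big|\int_s^te^{\eps|t-r|}\|d_r\|^2_{H^{-2}}\,dr\Big| .
\end{equation}

Take $\eps=\lambda$. Then (H) implies the bound for $S(t,s)$ on $H^\sigma$. Up to a factor $i$, the function $s\mapsto S(t,s)^*u$ also solves \eqref{eq:lin}, and it obeys the $L^2$ bound in (H). Hence \eqref{eq:LY} gives the bound for $S(t,s)^*$ on $H^\sigma$. By duality we obtain the bound for $S(t,s)$ on $H^{-2}$. Inserting the latter in \eqref{eq:LY} proves \eqref{eq:high}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:adapted}]
i) Let $K_1=1+\|\xi\|_{H^{-2}}$. We have $\|\pi_{\Lambda_N}\xi\|_{H^6}\le CN^{1/5}K_1$. By \eqref{eq:high},
\[
\|N^{-1/2}S(t,0)\pi_{\Lambda_N}\xi\|_{H^6}\le CK_1\eta(t),\qquad\eta(t)=e^{\lambda(t-T_N)}+N^{-1/20}e^{\lambda(t-T_N)/2}.
\]
The difference $d=\chi^N-\ph$ solves \eqref{eq:lin} with a source of $H^6$ norm at most $C\|d\|_{H^6}^2$, as long as $\|d\|_{H^6}\le1$. For $t\le T_N$,
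\[
\int_0^te^{\lambda(t-r)}\eta(r)^2\,dr\le Ce^{2\lambda(t-T_N)}+CN^{-1/10}(\log N)\,e^{\lambda(t-T_N)}.
\]
A continuity argument now gives, for large $N$ and $e^{\lambda(t-T_N)}\le c/K_1$,
\[
\|d_t\|_{H^6}\le CK_1\eta(t),\qquad\|d_t-N^{-1/2}S(t,0)\pi_{\Lambda_N}\xi\|_{H^6}\le CK_1^2\big(e^{2\lambda(t-T_N)}+o(1)\big).
\]
The remaining time interval, up to $T_N+s_0$, has a length independent of $N$. There we use global well-posedness and enlarge the constant. This proves \eqref{eq:a}. Since $\pi_{\Lambda_N}\xi\to\xi$ in $H^{-2}$, Lemma \ref{lm:lin} gives \eqref{eq:b}.

ii) The derivation of \eqref{eq:LY} did not use the growth bound in (H). For stationary $\ph$ it gives
\[
\|e^{nA}d\|_{H^2}\le Ce^{\eps n/2}\|d\|_{H^2}+C_{n,\eps}\|d\|_{H^{-2}} .
\]
Hennion's theorem \cite{He} states that such an inequality, with a compact embedding of the stronger space in the weaker one, bounds the essential spectral radius by the growth rate of the first coefficient. The essential spectral radius of $e^A$ on $H^2$ is thus at most one. Conjugating with powers of a resolvent of $A$, we obtain the same spectral picture on $H^{-2}$, $L^2$ and $H^6$.

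Outside the unit disc, the spectrum of $e^A$ therefore consists of isolated eigenvalues of finite multiplicity, which come from eigenvalues of $A$. It follows that $E$ is a finite-dimensional space of smooth functions. On each of these Sobolev spaces,
\[
\|e^{tA}(1-\Pi)\|\le Ce^{\lambda_1t},\qquad t\ge0,
\]
for some $\lambda_1<\lambda$. By semisimplicity, $e^{t(A-\lambda)}|_E$ is bounded for $t\in\bR$. In particular, (H) holds.

Let $\mathsf r(d)$ be the nonlinear part of the equation for $d=\ph^\zeta-\ph$. The required asymptotics is equivalent to
\[
d_s=e^{sA}\zeta+\int_{-\infty}^se^{(s-r)A}\,\mathsf r(d_r)\,dr,\qquad\sup_{s\le s_*}e^{-\lambda s}\|d_s\|_{H^6}<\infty .
\]
On any ball for this weighted norm, the right side is a contraction once $s_*$ is sufficiently negative. This gives existence, uniqueness and continuity in $\zeta$, with a remainder $O(\|\zeta\|^2e^{2\lambda s})$. The solution extends to all times, and it is normalized by conservation of mass.

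Finally, $\zeta_N$ is bounded for fixed $\xi$, and
\[
N^{-1/2}e^{(T_N+s)A}\xi-e^{sA}\zeta_N\to0\quad\text{in }H^{-2}.
\]
This proves \eqref{eq:a} and \eqref{eq:b}.
\end{proof}

\section{An Unstable Standing Wave}\label{app:C}

\begin{proof}[Proof of Theorem \ref{thm:3} iii)]
Let $\ph$ minimize $\|\nabla\ph\|_2^2+\frac g2\|\ph\|_4^4$ among normalized odd functions of $x_1$. We can take $\ph$ real, and nonnegative on $(0,1/2)$. It is smooth and satisfies $\cE'(\ph)=0$, where $\mu$ is the Lagrange multiplier. As $g\to0$,
\[
\ph\to\sqrt2\sin(2\pi x_1)\ \text{ in }H^1,\qquad\mu=4\pi^2+\tfrac32g+o(g).
\]
Writing $d=d_1+id_2$, we have
\[
A(d_1,d_2)=(L_-d_2,-L_+d_1),\qquad L_\pm=-\Delta-\mu+(2\pm1)g\ph^2 .
\]
We decompose according to the momentum $p_\perp$ in the variables $x_2,x_3$, and take $g$ small.

If $|p_\perp|>2\pi$, both $L_+$ and $L_-$ are positive. The eigenvalues of $A$ are then imaginary.

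If $|p_\perp|=2\pi$, the lowest eigenvalue of $L_\pm$ is $(\frac12\pm1)g+o(g)$, and all other eigenvalues are positive. So $L_+>0$, while $L_-$ has exactly one negative eigenvalue. The self-adjoint operator $L_+^{1/2}L_-L_+^{1/2}$ then has exactly one negative eigenvalue $-\lambda^2$. On smooth functions, the two diagonal blocks of $-A^2$ are conjugate to this operator. Hence $\lambda$ is a semisimple eigenvalue of $A$, and it is the only one with positive real part in these sectors.

If $p_\perp=0$, we treat even and odd functions of $x_1$ separately. In each class, $A$ is a bounded perturbation of size $O(g)$ of a skew-adjoint operator with eigenvalues $\pm4\pi^2i(j^2-1)$, $j\ge0$. These are uniformly separated and simple, except for a double eigenvalue at zero. The spectrum of $A$ is symmetric under reflection in the real and imaginary axes. The simple eigenvalues therefore stay on the imaginary axis. The two eigenvalues near zero are opposite to each other. One of them vanishes, because $L_-\ph=0$ in the odd class and $L_+\partial_1\ph=0$ in the even class. Hence both vanish.

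Thus $\lambda>0$ is the only eigenvalue of $A$ with positive real part, and it is semisimple.
\end{proof}

\end{document}
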